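\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathbf M}
\newcommand{\II}{\mathbf I}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\rA}{\overline{\mathcal A}}
\newcommand{\rT}{\overline{\mathcal T}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cur}[1]{[\![#1]\!]}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
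\newtheorem{remark}[theorem]{Remark}

\title{The domain of the $L^1$-relaxed area\\ in arbitrary dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all $n$ and $N$ we characterize the maps $u:\Om\subset\R^n\to\R^N$ whose
graph has finite $L^1$-relaxed area. A bounded map has this property exactly
when it admits a \emph{lifting}, that is, a Cartesian current whose
one-dimensional slices are represented by paths, with bounds on the lengths of
these paths and on the areas of the discs they span. For the area of Tonelli,
which is comparable with the Euclidean one, we compute the relaxation exactly:
it is the minimum of an explicit measure over all liftings. The Euclidean
relaxed area is also the minimum of a measure over all liftings, so that its
nonlocality is entirely due to the choice of the lifting.
\end{abstract}

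\noindent{\bf AMS (MOS) subject classification:} 49Q15, 49Q20, 49J45, 28A75.

\tableofcontents

\section{Introduction}\label{sec:intro}

Which nonsmooth maps have a graph of finite area? In codimension one they are
the functions of bounded variation. The aim of this paper is to answer the
question in every dimension and codimension.

Let $\Om\subset\R^n$ be a bounded open set and let $v\in C^1(\Om,\R^N)$. For
$I=\{i_1<\dots<i_j\}\subseteq\{1,\dots,n\}$ put
$\partial_Iv:=\partial_{i_1}v\wedge\dots\wedge\partial_{i_j}v$, with the
convention $|\partial_\emptyset v|=1$. The area of the graph of $v$ is
\begin{equation}\label{eq:area}
\A(v,\Om)=\int_\Om\Big(\sum_I|\partial_Iv|^2\Big)^{1/2}dx,
\end{equation}
and the relaxed area of $u\in L^1(\Om,\R^N)$ is
\begin{equation}\label{eq:relax}
\rA(u,\Om):=\inf\Big\{\liminf_{k\to\infty}\A(v_k,\Om):\
v_k\in C^1(\Om,\R^N),\ v_k\to u\text{ in }L^1\Big\}.
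\end{equation}
For $n,N\ge2$ the domain of $\rA$ is strictly smaller than $BV$. Moreover, as
conjectured by De Giorgi \cite{DG} and proved by Acerbi and Dal Maso \cite{AD},
$\rA(u,\cdot)$ need not be subadditive, so it has no integral representation in
terms of $u$. Its value has been found for the symmetric triple junction
\cite{BP,Sc1} and, by Bellettini, Elshorbagy and Scala \cite{BES}, for the
vortex map $x/|x|$ on a disc. Upper bounds are available for planar maps jumping
along a curve \cite{BPT} and for planar Sobolev maps into the circle \cite{BSS}.
The description of the domain and of the expression of $\rA$ is the general
problem which motivates \cite{BES}.

More is known for two variants. If $L^1$ convergence is replaced by strict
convergence in $BV$, the relaxed area is a measure when $n=2$ \cite{Sc2}, but not
when $n=N=3$ \cite{CM}; see \cite{MS} for a recent account. If the approximating
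maps are constrained to take values in the circle, the relaxation can be
described by liftings to the real line \cite{BMS}.

The usual tool for the unconstrained problem is the theory of Cartesian currents
of Giaquinta, Modica and Sou\v cek \cite{GMS}. A map of finite relaxed area
underlies a Cartesian current, but the current retains too little information
about the approximating graphs. Sheets with opposite orientations cancel in it,
and it does not record that a smooth graph over a square is a disc rather than a
surface with handles. Both losses affect the area; see \cite{BES} and the
``double eight'' example recalled in \cite{MS}.

We show that it is enough to add one piece of information, namely the
\emph{order} in which the one-dimensional slices of the current are travelled.
A \emph{lifting} $\Gamma=(\gamma,T)$ of a bounded map $u$ consists of a
Cartesian current $T$ over $u$ and, for almost every segment $[a,b]$ parallel to
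a coordinate axis, a path $\gamma_{[a,b]}$ in $\R^N$ from $u(a)$ to $u(b)$ which
represents the corresponding slice of $T$. The paths are taken up to homotopies
of vanishing area, and paths over adjacent segments concatenate. Almost every
coordinate rectangle $R\subset\Om$ of positive dimension then has a cost:
\begin{itemize}
\item the length of $\gamma_R$, if $\dim R=1$;
\item the least area of discs which span the loop $\gamma_{\partial R}$ and
carry the slice of $T$ over $R$, if $\dim R=2$;
\item the mass of the slice of $T$ over $R$, projected to $\R^N$, if
$\dim R\ge3$.
\end{itemize}
We require that the cost of the rectangles parallel to the axes $e_i$, $i\in I$,
has a finite variation measure $|\Gamma|_I$, and we put
$|\Gamma|_\emptyset:=\mathcal L^n$. The precise definitions are in Section
\ref{sec:liftings}. They do not involve any approximation of $u$.

This is in the spirit of Tonelli's theorem, which characterizes continuous scalar
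functions of finite area by their variations along coordinate lines
\cite[Ch.~V]{Saks}. We accordingly call
\begin{equation}\label{eq:tonelli}
\T(v,\Om):=\int_\Om\sum_I|\partial_Iv|\,dx
\end{equation}
the \emph{Tonelli area}, and we define $\rT$ as in \eqref{eq:relax}. Since
$\A\le\T\le2^{n/2}\A$, the functionals $\rA$ and $\rT$ have the same domain. Our
main result is the following.

\begin{theorem}\label{thm:main}
Let $n,N\ge1$, let $\Om\subset\R^n$ be a bounded Lipschitz open set, and let
$u\in L^\infty(\Om,\R^N)$. Then $\rA(u,\Om)<\infty$ if and only if $u$ has a
lifting. In this case
\begin{equation}\label{eq:main}
\rT(u,\Om)=\min\Big\{\sum_I|\Gamma|_I(\Om):\ \Gamma\text{ is a lifting of }u\Big\}.
\end{equation}
A map $u\in L^1(\Om,\R^N)$ has finite relaxed area if and only if its projections
onto the balls $\{|y|\le M\}$ have liftings for which the sum in \eqref{eq:main}
is bounded independently of $M$.
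\end{theorem}

In codimension two the current can be omitted, whatever the dimension. Only
lengths and the classical disc-type Plateau problem remain. A \emph{path lifting}
is a family $\gamma$ as above, the cost of a two-dimensional rectangle being now
the least area of a disc spanning $\gamma_{\partial R}$ (see Section
\ref{sec:codim2}).

\begin{cor}\label{cor:codim2}
Let $\Om$ and $u\in L^\infty(\Om,\R^N)$ be as in Theorem \ref{thm:main}, and let
$\min\{n,N\}\le2$. Then $\rA(u,\Om)<\infty$ if and only if $u$ has a path
lifting, and in this case
\[
\rT(u,\Om)=\mathcal L^n(\Om)+\min_\gamma\Big\{\sum_i|\gamma|_{\{i\}}(\Om)
+\sum_{i<l}|\gamma|_{\{i,l\}}(\Om)\Big\}.
\]
\end{cor}

Liftings also account for the nonlocality of the Euclidean relaxed area. There
is a natural notion of convergence of smooth maps to a lifting $\Gamma$, and we
denote by $\A_\Gamma$ the relaxation of $\A$ with respect to it, regarded as a
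function of the open set (Definition \ref{def:AGamma}).

\begin{theorem}\label{thm:measure}
Let $\Om$ and $u\in L^\infty(\Om,\R^N)$ be as in Theorem \ref{thm:main}. For every
lifting $\Gamma$ of $u$, the set function $\A_\Gamma$ is the restriction to open
sets of a Borel measure, and
\begin{equation}\label{eq:sandwich}
\Big(\sum_I|\Gamma|_I^2\Big)^{1/2}\le\A_\Gamma\le\sum_I|\Gamma|_I,
\end{equation}
where the left-hand side is the total variation of the vector measure
$(|\Gamma|_I)_I$. If $\rA(u,\Om)<\infty$, then
\begin{equation}\label{eq:main2}
\rA(u,\Om)=\min\{\A_\Gamma(\Om):\ \Gamma\text{ is a lifting of }u\}.
\end{equation}
\end{theorem}

Thus subadditivity can fail only because optimal liftings on overlapping sets do
not match. Unlike \eqref{eq:main}, formula \eqref{eq:main2} is not fully
explicit. The bounds \eqref{eq:sandwich} determine $\A_\Gamma$ where the measures
$|\Gamma|_I$ are mutually singular, but we do not have a closed formula for its
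density in general.

Let us describe the proofs. For the lower bound we measure the distance between
two paths by the least area of a homotopy between them. A bound on the area of a
graph is then a $BV$ bound on the path traced over a segment, as a function of
the segment. The compactness argument of Ambrosio \cite{Am} for maps of bounded
variation into a metric space produces the lifting.

For the upper bound we sample a lifting on a random grid and fill the cells in
order of increasing dimension. The paths fill the edges, and discs fill the
two-dimensional faces. From dimension three on, the Hurewicz theorem converts a
current into a map of the same volume; this idea is due to White \cite{Wh1}. We
then compose with a map which collapses most of $\Om$ onto the vertices of the
grid. The use of generic grids goes back to the deformation theorem of Federer
and Fleming and to \cite{Wh2}. The point here is that, for the Tonelli area, the
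collapse costs nothing on average. A relative version of the same construction
glues two approximations of one lifting, and this gives Theorem
\ref{thm:measure}.

Section \ref{sec:prelim} contains the preliminaries, and liftings are introduced
in Section \ref{sec:liftings}. The lower and upper bounds are proved in Sections
\ref{sec:lower} and \ref{sec:upper}, and Theorem \ref{thm:measure} in Section
\ref{sec:gluing}. In Section \ref{sec:codim2} we prove Corollary
\ref{cor:codim2} and work out the case of the vortex map.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

We fix a closed ball $K\subset\R^N$ containing the values of the bounded map $u$.
The letter $C$ denotes constants depending only on $n$, $N$, $K$ and $\Om$. For
$U\subset\R^n$ we write $U_r$ for the open $r$-neighbourhood of $U$ in the maximum
norm.

\begin{lemma}[\textbf{Reductions}]\label{lem:red}
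Let $\mathcal F$ be either $\A$ or $\T$.
\begin{itemize}
\item[(i)] The relaxation $\overline{\mathcal F}$ does not change if locally
Lipschitz maps $v_k$ are allowed. If $u$ takes values in $K$, one may require the
same of $v_k$.
\item[(ii)] If $u_M$ is the projection of $u\in L^1$ onto $\{|y|\le M\}$, then
$\overline{\mathcal F}(u,\Om)=\sup_M\overline{\mathcal F}(u_M,\Om)$.
\item[(iii)] If $\Om$ is Lipschitz, then
$\overline{\mathcal F}(u,\Om)=\sup\{\overline{\mathcal F}(u,A):A\Subset\Om\text{ open}\}$.
\end{itemize}
\end{lemma}

\begin{proof}
The first assertion of (i) follows by mollification with a partition of unity.
Composition on the left with a $1$-Lipschitz map does not increase any
$|\partial_Iv|$. This gives the second assertion and, together with lower
semicontinuity, (ii).

For (iii) take a smooth vector field $X$ pointing strictly inwards along
$\partial\Om$. For small $t>0$ the map $\Phi_t:={\rm id}+tX$ is a diffeomorphism
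with $\Phi_t(\Om)\Subset\Om$. By the chain rule,
$\mathcal F(v\circ\Phi_t,\Om)\le(1+Ct)\mathcal F(v,\Phi_t(\Om))$, and the same
inequality follows for $\overline{\mathcal F}$. Since $u\circ\Phi_t\to u$ in
$L^1(\Om)$, we conclude by lower semicontinuity.
\end{proof}

\subsection{Cells and random grids}

A \emph{cell of type $I$} is a set $R=R_1\times\dots\times R_n$, where
$R_i=[a_i,b_i]$ with $a_i<b_i$ for $i\in I$, and $R_i=\{a_i\}$ for $i\notin I$. It
is oriented by $(e_i)_{i\in I}$. We also write $R=R'\times\{a\}$, where
$R'\subset\R^I$ and $a\in\R^{I^c}$. Cells of dimension one are called \emph{edges}.
For a Lipschitz map $f$ on $R$ we put
$\Vol(f,R):=\int_R|\partial_If|\,d\mathcal H^{|I|}$; this equals $1$ if $R$ is a
point.

The cells of type $I$ contained in an open set $A$ form an open subset $\RR_I(A)$
of $\R^{n+|I|}$, and ``almost every cell'' refers to Lebesgue measure on this set.
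A \emph{cut} of $R$ is its division into two cells $R^-$ and $R^+$ by a hyperplane
$\{x_i=t\}$, with $i\in I$ and $a_i<t<b_i$. ``Almost every cut'' refers to the
pair $(R,t)$.

\begin{definition}[\textbf{Domination}]\label{def:dom}
Let $c:\RR_I(A)\to[0,\infty]$ be measurable. A finite Borel measure $\mu$ on $A$
\emph{dominates $c$ in $A$} if, for almost every rectangle $R'\subset\R^I$,
\begin{equation}\label{eq:dom}
\int_Ec(R'\times\{a\})\,da\le\mu(R'\times E)
\end{equation}
for all Borel sets $E\subset\R^{I^c}$ with $R'\times E\subset A$.
\end{definition}

It suffices to check \eqref{eq:dom} for compact $E$. For example,
$|\partial_Iv|\,dx$ dominates $R\mapsto\Vol(v,R)$.

A \emph{grid} is the cell complex determined by a locally finite family of
coordinate hyperplanes. Given countably many properties which hold for almost
every cell or almost every cut, we call a grid \emph{generic} if they hold for all
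cells and cuts formed with its hyperplanes. By Fubini's theorem almost every grid
is generic.

Fix $h>0$. Let $z$ be uniformly distributed in $[0,h)^n$. Given $z$, choose
independent uniformly distributed points
\[
t_{i,m}\in J_{i,m}:=\big(z_i+mh,\ z_i+(m+1)h\big),\qquad 1\le i\le n,\ m\in\Z.
\]
The hyperplanes $\{x_i=t_{i,m}\}$ form the \emph{random grid of size $h$}. It is
almost surely generic, and its edges are shorter than $2h$. For a bounded Borel
set $U$ we denote by $\G(U)$ the finite complex formed by the $n$-dimensional
cells of the grid which meet $U_{2h}$, together with all their faces. Its union
contains $U_{2h}$ and is contained in $U_{4h}$.

For $0<\eta<h/2$ we call \emph{plateaus} the intervals obtained by shortening each
$J_{i,m}$ by $\eta$ at both ends. Let $\theta_i:\R\to\R$ be the continuous function
which equals $t_{i,m}$ on the plateau in $J_{i,m}$ and is affine between
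consecutive plateaus. Then $\theta_i$ is nondecreasing and $|\theta_i(s)-s|<2h$.
We put
\[
\Theta_\eta(x):=(\theta_1(x_1),\dots,\theta_n(x_n)).
\]

\begin{lemma}[\textbf{Averaging and collapsing}]\label{lem:grid}
\ \begin{itemize}
\item[(i)] If $\mu$ dominates $c$ in $A$, and $B\subset A$ is open or compact, then
\[
\E\sum_{R\subset B}h^{n-|I|}c(R)\le\mu(B),
\]
where the sum runs over the cells of type $I$ of the random grid.
\item[(ii)] If $f$ is Lipschitz on the union of $\G(U)$, then
\[
\limsup_{\eta\to0}\T(f\circ\Theta_\eta,U)\le\sum_{R\in\G(U)}h^{n-\dim R}\Vol(f,R).
\]
\item[(iii)] Let $\chi:\R^n\to[0,1]$ satisfy $4\sqrt n\,h\Lip(\chi)\le1$, and put
$\Psi_\eta:={\rm id}+\chi\,(\Theta_\eta-{\rm id})$. If $v$ is locally Lipschitz in
$U_{2h}$, then
\[
\E\,\T(v\circ\Psi_\eta,U)\le C\,\T(v,U_{2h}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix $z$ and the points $t_{i,m}$ with $i\in I$. They divide $\R^I$ into
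rectangles $R'$. The expectation with respect to the remaining points is
\[
\sum_{R'}\int_{\{a:\,R'\times\{a\}\subset B\}}c(R'\times\{a\})\,da
\le\sum_{R'}\mu\big(B\cap(R'\times\R^{I^c})\big).
\]
The last sum equals $\mu(B)$ almost surely, because only countably many
coordinate hyperplanes have positive measure.

(ii) Fix $I$ and integrate first in the variables $x_i$, $i\in I$. Suppose that all
the other variables lie in plateaus. Then $\Theta_\eta$ maps the corresponding
$I$-plane onto an $I$-plane of the grid, and by a change of variables the integral
of $|\partial_I(f\circ\Theta_\eta)|$ is at most the sum of $\Vol(f,R)$ over the cells
$R\in\G(U)$ of type $I$ in that plane. Each plane of the grid is obtained from a set
of values of $x_{I^c}$ of measure at most $h^{n-|I|}$. The remaining values of
$x_{I^c}$ have measure $O(\eta)$, and for them the integral is at most
$\big(\Lip(f)\,{\rm diam}\,U_{2h}\big)^{|I|}$.

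(iii) Put $\xi(x):=\Theta_\eta(x)-x$ and $w(x):=\prod_i(1+\theta_i'(x_i))$. Owing to
the random shift $z$, the processes $s\mapsto\theta_i(s)-s$ are stationary. They are
also bounded and independent. Hence the joint law of $(\xi(x),w(x))$ does not depend
on $x$, and $\E\,\theta_i'=1$, so that $\E\,w=2^n$.

For a fixed vector $\xi$ with $|\xi|\le2\sqrt n\,h$, the map $x\mapsto x+\chi(x)\xi$ is
injective, with Jacobian at least $1/2$. Therefore, for every Borel function $g\ge0$,
\begin{equation}\label{eq:stat}
\E\int_Ug(\Psi_\eta(x))\,w(x)\,dx=\E\Big[w(0)\int_Ug\big(x+\chi(x)\xi(0)\big)\,dx\Big]
\le2^{n+1}\int_{U_{2h}}g\,dx.
\end{equation}
In particular, almost surely $v$ is differentiable at $\Psi_\eta(x)$ for almost every
$x\in U$. The $i$-th row of $\nabla\Psi_\eta$ has norm at most $2(1+\theta_i')$, so all
minors of $\nabla\Psi_\eta$ are bounded by $Cw$. The claim follows from the chain rule
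and \eqref{eq:stat} with $g=\sum_I|\partial_Iv|$.
\end{proof}

\subsection{Currents}\label{sec:currents}

We refer to \cite{Fe,GMS}. Let $\II_j$ be the space of integral $j$-currents
supported in $K$, with mass $\M$ and integral flat norm $\F$. It is a separable metric
space, reduced to $\{0\}$ if $j>N$. By the cone construction, every cycle $Z\in\II_j$
with $j\ge1$ can be written as
\begin{equation}\label{eq:fill}
Z=\partial S,\qquad S\in\II_{j+1},\qquad\M(S)\le C\,\F(Z).
\end{equation}

A \emph{Cartesian current over} $u:A\to K$ is an integer rectifiable $n$-current $T$ in
$A\times\R^N$, of finite mass and supported in $A\times K$, such that $\partial T=0$ in
$A\times\R^N$ and $T(\phi\,dx)=\int_A\phi(x,u(x))\,dx$ for all test functions $\phi$.
The graph $G_v$ of a locally Lipschitz map $v:A\to K$ of finite area is an example.

For a cell $R=R'\times\{a\}$ of type $I$, slice $T$ by $\{x_{I^c}=a\}$, restrict the
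slice to $R\times\R^N$, and project it to $\R^N$. We call the result $T_R$, the sign
being chosen so that $(G_v)_R=v_\sharp\cur R$. Slicing theory \cite[4.3]{Fe} gives the
following facts. The map $R\mapsto T_R$ is defined almost everywhere and is measurable
with values in $\II_{|I|}$. We have $T_R=T_{R^-}+T_{R^+}$ for almost every cut. Finally,
for almost every $R$,
\begin{equation}\label{eq:chain}
\partial T_R=\sum_F\pm T_F,\qquad\text{where }\ \partial\cur R=\sum_F\pm\cur F .
\end{equation}

We shall also use that if Cartesian currents $T_k$ of equibounded mass converge weakly
to $T$, then along a subsequence
\begin{equation}\label{eq:sliceconv}
\F\big((T_k)_R-T_R\big)\to0\qquad\text{for almost every cell }R.
\end{equation}
Indeed, locally $T_k-T=P_k+\partial Q_k$, with integer rectifiable $P_k$ and $Q_k$ whose
masses tend to $0$. The flat norm in \eqref{eq:sliceconv} is bounded by the masses of
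the slices of $P_k$ and $Q_k$ over $R$ and of $Q_k$ over the facets of $R$. These masses
tend to $0$ in $L^1_{\rm loc}(\RR_I(A))$.

\subsection{Paths modulo homotopies of vanishing area}

A \emph{path} is a Lipschitz map $\alpha:[0,1]\to K$, and $\ell(\alpha)$ is its length.
For two paths we put
\[
d(\alpha,\beta):=\inf_H\Big\{\Vol(H,[0,1]^2)+\ell(H(0,\cdot))+\ell(H(1,\cdot))\Big\},
\]
where $H:[0,1]^2\to K$ is Lipschitz with $H(\cdot,0)=\alpha$ and $H(\cdot,1)=\beta$.
This is a pseudo-distance, and we denote by $\PP$ the associated metric space. It is a
metric version of the space of thin homotopy classes used in the theory of holonomy
\cite{Ba}.

Lipschitz reparametrizations which fix the endpoints do not change the class of a
path, because they are joined to the identity by a homotopy with one-dimensional
image. The number $d(\alpha,\beta)$ controls the distances between corresponding
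endpoints, and also $\F(\cur\alpha-\cur\beta)$. So a class $p\in\PP$ has well-defined
endpoints and a current $\cur p\in\II_1$, and these depend continuously on $p$. We put
\[
L(p):=\inf\{\ell(\alpha):\alpha\in p\}.
\]
The affine homotopy shows that
\begin{equation}\label{eq:affine}
d(\alpha,\beta)\le|\alpha(0)-\beta(0)|+|\alpha(1)-\beta(1)|
+\|\alpha-\beta\|_\infty\big(\ell(\alpha)+\ell(\beta)\big).
\end{equation}

\begin{lemma}[\textbf{Properties of $\PP$}]\label{lem:paths}
The sublevel sets of $L$ are compact. In particular $L$ is lower semicontinuous and
$\PP$ is separable. Concatenation is well defined on classes and, whenever both
concatenations make sense,
\begin{equation}\label{eq:concat}
d(p*q,p'*q')\le C\big(d(p,p')+d(q,q')\big).
\end{equation}
\end{lemma}

\begin{proof}
If $L(p_k)\le\lambda$, choose representatives of constant speed and length at most
$\lambda+1/k$. A subsequence converges uniformly to a path of length at most $\lambda$.
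By \eqref{eq:affine} it also converges with respect to $d$.

To prove \eqref{eq:concat}, let $H$ and $H'$ be homotopies from representatives of $p$
and $q$ to representatives of $p'$ and $q'$. The paths $H(1,\cdot)$ and $H'(0,\cdot)$
have the same endpoints. Place $H$ and $H'$ side by side, and insert between them the
affine homotopy from $H(1,\cdot)$ to $H'(0,\cdot)$. Its area is at most
$C\big(\ell(H(1,\cdot))+\ell(H'(0,\cdot))\big)$. The result is a homotopy between
reparametrizations of the two concatenations. This proves \eqref{eq:concat}, and also
that the class of a concatenation does not depend on the representatives.
\end{proof}

\section{Liftings}\label{sec:liftings}

Put $X_0:=K$, $X_1:=\PP$, and $X_j:=\II_j$ for $j\ge2$. On each of these spaces we
write $\dist$ for the minimum of $1$ and the distance. A Lipschitz map $f:R\to K$ on a
$j$-dimensional cell determines an element $f[R]\in X_j$. This is its value if $j=0$,
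its class as a path if $j=1$, and $f_\sharp\cur R$ if $j\ge2$.

\begin{definition}[\textbf{Lifting}]\label{def:lifting}
Let $A\subset\R^n$ be a bounded open set and let $u:A\to K$ be measurable. Let $T$ be a
Cartesian current over $u$, and let $R\mapsto\gamma_R\in\PP$ be a measurable map defined
on the edges contained in $A$. Assume that
\begin{itemize}
\item[(L1)] for almost every edge $R=[a,b]$, the class $\gamma_R$ goes from $u(a)$ to
$u(b)$, and $\cur{\gamma_R}=T_R$;
\item[(L2)] $\gamma_R=\gamma_{R^-}*\gamma_{R^+}$ for almost every cut of an edge.
\end{itemize}
For $\Gamma=(\gamma,T)$ and a cell $R$ of dimension $j$, define $\Gamma_R\in X_j$ and the
\emph{cost} $c(R)$ by
\[
\begin{array}{lll}
j=0,\ R=\{x\}:\qquad&\Gamma_R:=u(x),\qquad&c(R):=1,\\[2pt]
j=1:&\Gamma_R:=\gamma_R,&c(R):=L(\gamma_R),\\[2pt]
j=2:&\Gamma_R:=T_R,&c(R):=\inf\liminf_k\Vol(f_k,R),\\[2pt]
j\ge3:&\Gamma_R:=T_R,&c(R):=\M(T_R).
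\end{array}
\]
The infimum runs over the sequences of Lipschitz maps $f_k:R\to K$ such that
$f_k[R]\to T_R$ and $f_k[e]\to\gamma_e$ for the four edges $e$ of $R$. We call $\Gamma$
a \emph{lifting of $u$} if, in addition,
\begin{itemize}
\item[(L3)] for each $I$, the restriction of $c$ to $\RR_I(A)$ is dominated by a finite
measure.
\end{itemize}
\end{definition}

In each dimension, $c(R)$ is a lower semicontinuous function of the values of $\Gamma$
on $R$ and on its faces. In particular $c$ is measurable. By (L3) it is finite almost
everywhere.

\begin{definition}[\textbf{Convergence to a lifting}]\label{def:conv}
Let $v_k:A\to K$ be locally Lipschitz. We write $v_k\to\Gamma$ \emph{in $A$} if
\[
\sum_I\int_{\RR_I(A)}\dist(v_k[R],\Gamma_R)\,dR\to0 .
\]
\end{definition}

This convergence implies $v_k\to u$ in $L^1(A)$. It also implies that, along a
subsequence, $v_k[R]\to\Gamma_R$ for almost every cell.

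\subsection{Filling the cells of a grid}

The next lemma is the theorem of White \cite{Wh1} on least-area mappings, with
additional control on the current carried by the map. We repeat his argument in order
to obtain this control.

\begin{lemma}\label{lem:white}
Let $R$ be a cell of dimension $j\ge3$, let $g:\partial R\to K$ be Lipschitz, and let
$S\in\II_j$ satisfy $\partial S=g_\sharp\partial\cur R$. For every $\eps>0$ there is a
Lipschitz extension $f:R\to K$ of $g$ such that
\[
\Vol(f,R)\le\M(S)+\eps,\qquad\F(f_\sharp\cur R-S)\le\eps.
\]
\end{lemma}

\begin{proof}
If $j>N$ any extension will do, so let $j\le N$. It is enough to construct $f$ with
values in $\R^N$, since we can then project onto $K$.

The piecewise affine interpolants of $g$ on fine regular triangulations of $\partial R$
converge uniformly to $g$ and have bounded Lipschitz constants. The affine homotopies
from $g$ to these maps therefore have arbitrarily small volume. We use such a homotopy
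in a collar of $\partial R$ and subtract its current from $S$. In this way we may assume
that $g$ is piecewise affine, so that $\partial S$ is polyhedral.

By \cite[4.2.21]{Fe} there is an integral polyhedral chain $P_1$ with
$S-P_1=B+\partial B'$, where $\M(B)$, $\M(B')$ and $(\M(P_1)-\M(S))^+$ are as small as
we wish. The boundary of $B$ is polyhedral. The deformation theorem \cite[4.2.9]{Fe},
on a sufficiently fine grid, gives an integral polyhedral chain $P_2$ of small mass with
$\partial P_2=\partial B$. Thus $P:=P_1+P_2$ can be chosen so that
\[
\partial P=\partial S,\qquad\M(P)\le\M(S)+\eps,\qquad\F(P-S)\le\eps.
\]

Triangulate a large cube in $\R^N$ so that $P=\sum m_\sigma\cur\sigma$ is a simplicial
chain, with $m_\sigma>0$, and $g(\partial R)$ lies in the $(j-1)$-skeleton $Y$. For each
$\sigma$ choose $m_\sigma$ closed $j$-simplices in the interior of $R$, all these
simplices being pairwise disjoint. Map them affinely onto $\sigma$, preserving
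orientation. Let $R^\circ$ be the closure of the rest of $R$. We have now defined a map
$\partial R^\circ\to Y$.

The space $Y$ is $(j-2)$-connected, and $j-1\ge2$. So the only obstruction to extending
this map over $R^\circ$ lies in
\[
H^j\big(R^\circ,\partial R^\circ;\pi_{j-1}(Y)\big)\cong\pi_{j-1}(Y)\cong H_{j-1}(Y),
\]
where the last isomorphism is the Hurewicz theorem. The obstruction is the class of the
cycle $\partial S-\partial P=0$. Hence an extension $R^\circ\to Y$ exists. It can be
taken Lipschitz, because $Y$ is a Lipschitz neighbourhood retract, and it has zero
$j$-dimensional volume. The resulting map satisfies $\Vol(f,R)=\M(P)$ and
$f_\sharp\cur R=P$.
\end{proof}

\begin{lemma}[\textbf{Filling a complex}]\label{lem:filling}
Let $\Gamma$ be a lifting in $A$, and let $\G$ be a finite subcomplex of a generic grid,
contained in $A$. For every $\eps>0$ there is $\delta>0$ with the following property.
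Let $\G'\subset\G$ be a subcomplex, possibly empty, and let $g$ be a Lipschitz map from
its union to $K$ with $\dist(g[R],\Gamma_R)<\delta$ for all $R\in\G'$. Then $g$ has a
Lipschitz extension $f$ to the union of $\G$, with values in $K$, such that
\begin{itemize}
\item[(i)] $\dist(f[R],\Gamma_R)<\eps$ for every cell $R$ which is a union of cells of $\G$;
\item[(ii)] $\Vol(f,R)\le c(R)+\eps$ for every $R\in\G\setminus\G'$.
\end{itemize}
\end{lemma}

\begin{proof}
By (L2), \eqref{eq:concat} and the additivity of $T_R$, it suffices to obtain (i) for
$R\in\G$. At the vertices outside $\G'$ we put $f:=u$. We then proceed by induction on
the dimension, using the following claim.

\emph{Let $R\in\G$ have dimension $j\ge1$ and let $0<\delta<1$. Suppose that $f$ is
given on $\partial R$, with $\dist(f[F],\Gamma_F)<\delta$ for all facets $F$. Then $f$
extends to $R$ with $\dist(f[R],\Gamma_R)\le C\delta$ and $\Vol(f,R)\le c(R)+C\delta$.}

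If $j=1$, take a representative of $\gamma_R$ of length less than $c(R)+\delta$, and add
a segment shorter than $\delta$ at each end.

If $j=2$, the definition of $c(R)$ gives $f_0:R\to K$ with $\Vol(f_0,R)<c(R)+\delta$,
such that $f_0[R]$ and the four classes $f_0[e]$ are within $\delta$ of $T_R$ and
$\gamma_e$ respectively. Divide $R$ into $3\times3$ rectangles, and put a rescaled copy
of $f_0$ in the central one. Since $d(f_0[e],f[e])<2\delta$, we can put in each of the
four lateral rectangles a homotopy from $f_0|_e$ to $f|_e$ whose area and side lengths
add up to less than $2\delta$.

Consider the corner rectangle at a vertex $a$ of $R$. Its two inner sides carry paths
shorter than $2\delta$ from $f_0(a)$ to $f(a)$. Assign the constant value $f(a)$ to its
two outer sides, and fill it by the cone with vertex $f(a)$. This has area at most
$C\delta$. On each edge of $R$ the map so obtained is a reparametrization of $f$, so a
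collar of zero area restores the prescribed boundary values. The total area added to
that of $f_0$ is at most $C\delta$, and the current changes by at most $C\delta$ in mass.

If $j\ge3$, the cycle $f_\sharp\partial\cur R-\partial T_R$ has flat norm at most
$2j\delta$, by \eqref{eq:chain}. By \eqref{eq:fill} it equals $\partial S$ with
$\M(S)\le C\delta$. Apply Lemma \ref{lem:white} to $T_R+S$, with $\eps=\delta$.
\end{proof}

\subsection{The variation measures}

\begin{lemma}\label{lem:variation}
Let $\Gamma$ be a lifting in $A$. For each $I$ there is a least measure $|\Gamma|_I$
dominating $c$ on $\RR_I(A)$. If $\mu'$ dominates $c$ in an open set $A'\subset A$, then
$|\Gamma|_I\le\mu'$ on $A'$.
\end{lemma}

\begin{proof}
The cost is subadditive under the subdivision of a cell by a generic grid. This is clear
for lengths and masses. In dimension two it follows from Lemma \ref{lem:filling},
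applied to the subdivision with $\G'=\emptyset$.

Let $\mu$ dominate $c$ in $A$, let $\mu'$ dominate $c$ in $A'$, and let
$\phi\in C_c(A',[0,1])$. Take $R'$ and a compact set $E$ as in \eqref{eq:dom}. Subdivide
$R'$ by generic hyperplanes which are null for $\mu$ and $\mu'$, and partition $E$ into
Borel sets, so that $R'\times E$ is divided into pieces $B$ of small diameter. The
integral of $c$ corresponding to a piece $B$ is at most $\mu(B)$. If $B$ meets the
support of $\phi$, it is also at most $\mu'(B)$. Hence it is at most
$\phi(x_B)\mu'(B)+(1-\phi(x_B))\mu(B)$, for any $x_B\in B$.

Summing and letting the diameters tend to zero, we find that $\phi\mu'+(1-\phi)\mu$
dominates $c$ in $A$. By approximation in $L^1(\mu+\mu')$, the same holds when $\phi$ is
the characteristic function of a Borel subset of $A'$. So the measure equal to
$\mu\wedge\mu'$ on $A'$, and to $\mu$ elsewhere, dominates $c$.

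In particular the dominating measures are closed under finite minima. There is thus a
decreasing sequence of them whose total masses tend to the infimum, and its limit
$|\Gamma|_I$ dominates $c$. Taking $\mu=|\Gamma|_I$ above, the minimality of the total
mass gives $|\Gamma|_I\le\mu'$ on $A'$.
\end{proof}

We write $|\Gamma|:=\sum_I|\Gamma|_I$. Note that $|\Gamma|_\emptyset=\mathcal L^n$.

\begin{remark}\label{rem:components}
Let $T^I$ be the component of $T$ acting on the forms $dx_{I^c}\wedge dy^\beta$, regarded
as a measure with values in $\Lambda_{|I|}\R^N$. The projection to $\R^N$ of its
restriction to $(R'\times E)\times\R^N$ is $\pm\int_ET_{R'\times\{a\}}\,da$. Since
$\M(T_R)\le c(R)$ in every dimension, a subdivision into small boxes gives
\[
\|T^I\|(\,\cdot\times\R^N)\le|\Gamma|_I .
\]
For $|I|\ge3$ equality holds, because by slicing the left-hand side dominates $\M(T_R)$.
So $|\Gamma|$ differs from the sum of the masses of the components of $T$ only through
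the terms with $|I|=1$ and $|I|=2$.
\end{remark}

\begin{lemma}[\textbf{Null hyperplanes are negligible}]\label{lem:unique}
Let $\Gamma$ and $\Gamma'$ be liftings in $A$, and let $\Pi$ be a finite union of
coordinate hyperplanes with $|\Gamma|(\Pi\cap A)=|\Gamma'|(\Pi\cap A)=0$. If
$\Gamma_R=\Gamma'_R$ for almost every cell disjoint from $\Pi$, then this holds for
almost every cell.
\end{lemma}

\begin{proof}
By induction we may assume that $\Pi=\{x_i=0\}$. Only cells of a type $I\ni i$ with
$a_i<0<b_i$ need to be considered. Cut such a cell at generic levels $s<0<t$, and let
$R^0$ be the middle piece. The two liftings agree on the other two pieces. If $c'$
denotes the cost of $\Gamma'$, it follows that
\[
\dist(\Gamma_R,\Gamma'_R)\le C\big(c(R^0)+c'(R^0)\big).
\]
For currents this is the additivity of the slices. For edges it follows from
\eqref{eq:concat} and \eqref{eq:affine}, since $\gamma_{R^0}$ and $\gamma'_{R^0}$ have
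the same endpoints. The integral of the right-hand side in the variable $a\in\R^{I^c}$ is
at most $C(|\Gamma|+|\Gamma'|)(\{s\le x_i\le t\})$, which tends to $0$ as $s,t\to0$.
\end{proof}

\section{Lower bound}\label{sec:lower}

\begin{theorem}[\textbf{Compactness and lower semicontinuity}]\label{thm:lower}
Let $A\subset\Om$ be open, and let $v_k:A\to K$ be locally Lipschitz maps with
$\sup_k\T(v_k,A)<\infty$.
\begin{itemize}
\item[(i)] A subsequence converges in $A$ to a lifting $\Gamma$ of some map $u:A\to K$.
\item[(ii)] If $v_k\to\Gamma$ in $A$, and $|\partial_Iv_k|\,dx$ converges weakly$^*$ to
$\nu_I$ in $A$, then $|\Gamma|_I\le\nu_I$.
\end{itemize}
\end{theorem}

\begin{proof}
We pass to subsequences without relabelling. By compactness in $BV$ and the
Federer--Fleming theorem, $v_k\to u$ almost everywhere and $G_{v_k}$ converges to a
Cartesian current $T$ over $u$. By \eqref{eq:sliceconv} we may assume that
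$(v_k)_\sharp\cur R\to T_R$ for almost every cell. We may also assume that the weak$^*$
limits $\nu_I$ exist.

\smallskip
\emph{Step 1: convergence of the paths.} Fix $i$, and consider the continuous maps
\[
U_k:\RR_{\{i\}}(A)\to\PP,\qquad U_k(R):=v_k[R].
\]
Suppose that one of the $n+1$ coordinates of $R$ is changed by a small amount $\tau$,
and call $R^\tau$ the new edge. If an endpoint moves along the line of $R$, then
$d(U_k(R),U_k(R^\tau))$ is at most the length of $v_k$ over the segment added or
removed. If $R$ moves in a direction $e_l$ with $l\neq i$, the restriction of $v_k$ to
the swept rectangle is a homotopy between the two paths. Its area is the integral of
$|\partial_{\{i,l\}}v_k|$ over that rectangle, and its side lengths are the integrals of
$|\partial_lv_k|$ over two segments of length $|\tau|$. By Fubini's theorem, for every
compact $\mathcal K\subset\RR_{\{i\}}(A)$ and all small $\tau$,
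\begin{equation}\label{eq:BVpaths}
\int_{\mathcal K}d\big(U_k(R),U_k(R^\tau)\big)\,dR\le C|\tau|\,\T(v_k,A),\qquad
\int_{\mathcal K}L(U_k(R))\,dR\le C\,\T(v_k,A).
\end{equation}

Let $(p_m)$ be dense in $\PP$. By the first estimate and the Riesz--Kolmogorov theorem,
we may assume that $\dist(U_k(R),p_m)$ converges as $k\to\infty$, for every $m$ and
almost every $R$. By the second estimate and Fatou's lemma,
$\liminf_kL(U_k(R))<\infty$ for almost every $R$.

Fix an edge with both properties. By Lemma \ref{lem:paths} the sequence $U_k(R)$ has a
cluster point $\gamma_R$. Then $\dist(U_k(R),p_m)\to\dist(\gamma_R,p_m)$ for every $m$,
and hence
\[
\limsup_k\dist(U_k(R),\gamma_R)\le2\dist(\gamma_R,p_m).
\]
By density, $U_k(R)\to\gamma_R$. The map $\gamma$ is measurable, being an almost
everywhere limit of continuous maps. Properties (L1) and (L2) pass to the limit, because
endpoints, currents and concatenation are continuous on $\PP$.

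\smallskip
\emph{Step 2: the costs.} Put $\Gamma:=(\gamma,T)$. For almost every cell $R$ we have
$v_k[F]\to\Gamma_F$ for $F=R$ and for all faces $F$ of $R$. Therefore
\[
c(R)\le\liminf_k\Vol(v_k,R).
\]
In dimension two this is the definition of $c$. In the other dimensions it is the lower
semicontinuity of $L$ and $\M$. By Fatou's lemma, for almost every $R'$ and all compact
$E$ with $R'\times E\subset A$,
\[
\int_Ec(R'\times\{a\})\,da\le\liminf_k\int_{R'\times E}|\partial_Iv_k|\,dx
\le\nu_I(R'\times E).
\]
Thus $\nu_I$ dominates $c$. This proves (L3), and hence (i). The argument of Step 2 also
proves (ii).
\end{proof}

\section{Upper bound}\label{sec:upper}

\begin{theorem}[\textbf{Recovery sequence}]\label{thm:upper}
Let $\Gamma$ be a lifting in $\Om$, and let $A\Subset\Om$ be open. There are locally
Lipschitz maps $v_k:A\to K$ such that
\[
v_k\to\Gamma\ \text{ in }A,\qquad\limsup_k\T(v_k,A)\le|\Gamma|(\overline A).
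\]
\end{theorem}

\begin{proof}
\emph{Step 1: choice of the grid.} Let $h\in(0,1)$ be so small that $A_{4h}\Subset\Om$,
and consider the random grid of size $h$. By Lemma \ref{lem:grid}(i), the random variable
\[
Y_h:=\sum_{R\in\G(A)}h^{n-\dim R}c(R)
\]
satisfies $\E Y_h\le|\Gamma|(A_{4h})$.

Let $\RR^h_I$ be the set of cells in $\RR_I(A)$ all of whose sides are longer than $2h$.
For $R\in\RR^h_I$, let $R^*$ be the cell obtained by replacing each of the coordinates
$a_i$, $b_i$ of $R$ with the point $t_{i,m}$ lying in the same interval $J_{i,m}$. Then
$R^*$ is a union of cells of $\G(A)$. Put
\[
Z_h:=\sum_I\int_{\RR^h_I}\dist(\Gamma_{R^*},\Gamma_R)\,dR.
\]
Given $z$, the $n+|I|$ coordinates of $R^*$ are independent and uniformly distributed in
intervals of length $h$ containing the coordinates of $R$. Hence, with
$\tau\in\R^{n+|I|}$,
\[
\E Z_h\le C\sum_I\ \sup_{|\tau|_\infty<h}\int_{\RR^h_I}\dist(\Gamma_{R+\tau},\Gamma_R)\,dR .
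\]
The right-hand side tends to $0$ as $h\to0$, by Lusin's theorem for measurable maps into a
separable metric space.

Choose $\lambda_h\to\infty$ with $\lambda_h\E Z_h\to0$, and fix a generic grid on which
$Y_h+\lambda_hZ_h$ does not exceed its expectation. For these grids,
\begin{equation}\label{eq:goodgrid}
\limsup_{h\to0}Y_h\le|\Gamma|(\overline A),\qquad Z_h\to0 .
\end{equation}

\smallskip
\emph{Step 2: definition of the maps.} Apply Lemma \ref{lem:filling} to $\G=\G(A)$ and
$\G'=\emptyset$, with $\eps$ equal to $h$ divided by the number of cells of $\G(A)$. Let
$f_h$ be the resulting map, and put
\[
v_h:=f_h\circ\Theta_\eta .
\]
By Lemma \ref{lem:grid}(ii) we can choose $\eta<h^2$ so small that
\[
\T(v_h,A)\le\sum_{R\in\G(A)}h^{n-\dim R}\Vol(f_h,R)+h\le Y_h+2h .
\]

Suppose that $R\in\RR^h_I$ has all its coordinates in plateaus. Then $\Theta_\eta$ maps $R$
onto $R^*$, monotonically in each variable. So $v_h[R]=f_h[R^*]$, which is within $h$ of
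$\Gamma_{R^*}$. The other cells of $\RR_I(A)$ form a set whose measure tends to $0$ with
$h$. By \eqref{eq:goodgrid}, $v_h\to\Gamma$ in $A$, and the bound on the area holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u$ take values in $K$. If $\Gamma$ is a lifting of $u$, Theorem \ref{thm:upper} and
Lemma \ref{lem:red}(i) give $\rT(u,A)\le|\Gamma|(\Om)$ for all open $A\Subset\Om$. By Lemma
\ref{lem:red}(iii), $\rT(u,\Om)\le|\Gamma|(\Om)<\infty$.

Conversely, let $\rT(u,\Om)<\infty$. Take locally Lipschitz maps $v_k:\Om\to K$ with
$v_k\to u$ in $L^1$ and $\T(v_k,\Om)\to\rT(u,\Om)$. By Theorem \ref{thm:lower} a subsequence
converges to a lifting $\Gamma$ of $u$, and
\[
|\Gamma|(\Om)\le\sum_I\nu_I(\Om)\le\rT(u,\Om).
\]
This proves \eqref{eq:main}. The assertions on the domain of $\rA$ follow from
$\rA\le\rT\le2^{n/2}\rA$ and Lemma \ref{lem:red}(ii).
\end{proof}

\section{Gluing: the area of a lifting is a measure}\label{sec:gluing}

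In this section $\Gamma$ is a fixed lifting in $\Om$.

\begin{definition}[\textbf{The set function $\A_\Gamma$}]\label{def:AGamma}
For an open set $A\subset\Om$ we put
\begin{align*}
\A'_\Gamma(A)&:=\inf\Big\{\liminf_k\A(v_k,A):\ v_k\in\Lip_{\rm loc}(A,K),\ v_k\to\Gamma\text{ in }A\Big\},\\
\A_\Gamma(A)&:=\sup\{\A'_\Gamma(A'):\ A'\Subset A\text{ open}\}.
\end{align*}
\end{definition}

The next proposition says that approximations of $\Gamma$ chosen independently on the two
sides of a hyperplane can be joined at no cost. This is where it matters that they converge
to the same lifting, and not only to the same map.

\begin{prop}[\textbf{Gluing across hyperplanes}]\label{prop:glue}
Let $A'\Subset A\subset\Om$ be open, and let $\Pi$ be a finite union of coordinate
hyperplanes with $|\Gamma|(\Pi\cap\Om)=0$. Then $\A'_\Gamma(A')\le\A'_\Gamma(A\setminus\Pi)$.
\end{prop}

\begin{proof}
Let $v_k\to\Gamma$ in $A\setminus\Pi$, with $\A(v_k,A\setminus\Pi)$ tending to a finite limit
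$\Lambda$. We have to show that $\A'_\Gamma(A')\le\Lambda$. We may assume that
$v_k[R]\to\Gamma_R$ for almost every cell in $A\setminus\Pi$, and that the measures
$\T(v_k,\cdot)$ converge weakly$^*$ in $A\setminus\Pi$ to a finite measure $\nu$. Let $\rho$
be the distance from $\Pi$, and fix an open set $A''$ with $A'\Subset A''\Subset A$.

\smallskip
\emph{Step 1: choice of the grid.} Given $s>0$, fix $h\le s/(4\sqrt n)$ such that
$A'_{4h}\subset A''$. Let $\chi:\R^n\to[0,1]$ be $(1/s)$-Lipschitz, equal to $1$ on
$\{\rho\le3s\}$ and to $0$ on $\{\rho\ge4s\}$. Let $\Psi_\eta$ be as in Lemma
\ref{lem:grid}(iii). Put
\[
U:=A'\cap\{\rho<3s\},\qquad W:=A'\cap\{3s\le\rho\le4s\},\qquad
D_s:=\overline{A''}\cap\{s\le\rho\le5s\}.
\]
The set $D_s$ is a compact subset of $A\setminus\Pi$ and contains $W_{2h}$. For the random
grid of size $h$, let $\G:=\G(U)$, and let $\G'$ be the subcomplex of the cells contained in
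$\{\rho\ge s\}$. The cells of $\G$ lie in $\{\rho<4s\}$, and those of $\G'$ lie in $D_s$.
Define
\[
Y:=\sum_{R\in\G}h^{n-\dim R}c(R),\qquad
Y_k:=\sum_{R\in\G'}h^{n-\dim R}\Vol(v_k,R)+\liminf_{\eta\to0}\T(v_k\circ\Psi_\eta,W),
\]
where $\eta$ runs along a fixed sequence. By Lemma \ref{lem:grid}(i),(iii) and Fatou's lemma,
$\E Y\le|\Gamma|(\{\rho<4s\})$ and $\E Y_k\le C\,\T(v_k,D_s)$. Using Fatou's lemma once more,
\[
\E\Big(Y+\liminf_kY_k\Big)\le|\Gamma|(\{\rho<4s\})+C\,\nu(\{0<\rho\le5s\})=:\sigma(s).
\]
Observe that $\sigma(s)\to0$ as $s\to0$. We fix a generic grid with
$Y+\liminf_kY_k\le\sigma(s)$. In particular $v_k[R]\to\Gamma_R$ for all $R\in\G'$.

\smallskip
\emph{Step 2: the glued maps.} For all large $k$, Lemma \ref{lem:filling} gives a Lipschitz
map $f_k$ on the union of $\G$ which coincides with $v_k$ on the cells of $\G'$ and satisfies
\[
\sum_{R\in\G\setminus\G'}h^{n-\dim R}\Vol(f_k,R)\le Y+s .
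\]
Define
\[
w:=\begin{cases}f_k\circ\Theta_\eta&\text{in }U,\\
v_k\circ\Psi_\eta&\text{in }A'\cap\{\rho>2s\}.\end{cases}
\]
If $x\in A'$ and $2s<\rho(x)<3s$, then $\Psi_\eta(x)=\Theta_\eta(x)$. This point lies in a
cell of $\G$ all of whose points are within $4h\le s$ of $x$ in the maximum norm, hence in a
cell of $\G'$. So the two definitions agree, and $w:A'\to K$ is locally Lipschitz. By Lemma
\ref{lem:grid}(ii) and the choice of the grid, for infinitely many $k$ there is $\eta$ such
that
\begin{equation}\label{eq:glued}
w=v_k\ \text{ in }A'\cap\{\rho\ge4s\},\qquad\T(w,A'\cap\{\rho\le4s\})\le\sigma(s)+2s .
\end{equation}

\smallskip
\emph{Step 3: identification of the limit.} Let $s_m\to0$. Choose $k_m\to\infty$ and maps
$w_m$ satisfying \eqref{eq:glued} with $s=s_m$ and $k=k_m$. Taking $k_m$ large, we can also
ensure that
\[
\T\big(v_{k_m},A'\cap\{4s_m\le\rho\le1/q\}\big)\le\nu(\{0<\rho\le1/q\})+1/m
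\qquad\text{for }q=1,\dots,m.
\]
Then $\limsup_m\A(w_m,A')\le\Lambda$, and
\[
\lim_{q\to\infty}\limsup_m\T(w_m,A'\cap\{\rho<1/q\})=0.
\]
By Theorem \ref{thm:lower}, a subsequence converges in $A'$ to a lifting $\Gamma'$ with
$|\Gamma'|(\Pi\cap A')=0$. On any cell disjoint from $\Pi$ we have $w_m=v_{k_m}$ for large
$m$. Hence $\Gamma'_R=\Gamma_R$ for almost every such cell and, by Lemma \ref{lem:unique}, for
almost every cell in $A'$. So the subsequence converges to $\Gamma$ in $A'$, and
$\A'_\Gamma(A')\le\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
The set function $\A'_\Gamma$ is increasing. It is additive on disjoint open sets, because
cells are connected. Hence $\A_\Gamma$ is increasing, inner regular, and superadditive on
disjoint open sets. By Theorem \ref{thm:upper}, $\A_\Gamma\le|\Gamma|$.

To prove subadditivity, let $V'\Subset V\Subset A\cup B$ be open. Choose a finite union $\Pi$
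of $|\Gamma|$-null coordinate hyperplanes, so fine that each component of $\R^n\setminus\Pi$
meeting $V$ is compactly contained in $A$ or in $B$. Let $A'$ be the union of those components
meeting $V$ which are compactly contained in $A$, and let $B'$ be the union of the other
components meeting $V$. Then $A'\Subset A$ and $B'\Subset B$ are disjoint and cover
$V\setminus\Pi$. By Proposition \ref{prop:glue},
\[
\A'_\Gamma(V')\le\A'_\Gamma(V\setminus\Pi)\le\A'_\Gamma(A')+\A'_\Gamma(B')
\le\A_\Gamma(A)+\A_\Gamma(B).
\]
Thus $\A_\Gamma(A\cup B)\le\A_\Gamma(A)+\A_\Gamma(B)$. By the De Giorgi--Letta criterion
\cite[Theorem 1.53]{AFP}, $\A_\Gamma$ is the restriction of a Borel measure.

Let $v_k\to\Gamma$ in $A$ with bounded area. Pass to a subsequence which realizes the lower
limit of the areas and along which the limits $\nu_I$ exist. Since $\A(v_k,\cdot)$ is the total
variation of the vector measure $(|\partial_Iv_k|\,dx)_I$, lower semicontinuity gives
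$\lim_k\A(v_k,A)\ge|(\nu_I)_I|(A)$. By Theorem \ref{thm:lower}(ii) and Lemma
\ref{lem:variation}, $\nu_I\ge|\Gamma|_I$ on $A$. This proves the first inequality in
\eqref{eq:sandwich}.

Finally, $\rA(u,A)\le\A'_\Gamma(A)$ for every lifting $\Gamma$ of $u$ and every open
$A\Subset\Om$. So $\rA(u,\Om)\le\A_\Gamma(\Om)$ by Lemma \ref{lem:red}(iii). Conversely, by
Theorem \ref{thm:lower}(i), a recovery sequence for $\rA(u,\Om)$ with values in $K$ has a
subsequence converging to a lifting $\Gamma$ of $u$. For this lifting
$\A_\Gamma(\Om)\le\rA(u,\Om)$, and \eqref{eq:main2} follows.
\end{proof}

\section{Codimension two and the vortex map}\label{sec:codim2}

Let $\min\{n,N\}\le2$. Consider a measurable map $R\mapsto\gamma_R\in\PP$ on the edges in $\Om$
which satisfies (L2), and such that $\gamma_{[a,b]}$ goes from $u(a)$ to $u(b)$ for almost every
edge. Give an edge the cost $L(\gamma_R)$, and a two-dimensional cell the cost
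\[
P(R):=\inf\{\Vol(f,R):\ f\in\Lip(R,K),\ f[e]=\gamma_e\text{ for the four edges }e\text{ of }R\}.
\]
The construction for $j=2$ in the proof of Lemma \ref{lem:filling} shows that $P(R)$ depends
continuously on the four classes. It also shows that the infimum does not change if arbitrary
representatives of these classes are prescribed as boundary values. So $P(R)$ is the value of
the disc-type Plateau problem for the loop $\gamma_{\partial R}$, and $P$ is measurable and
subadditive.

We call $\gamma$ a \emph{path lifting} of $u$ if these costs are dominated by finite measures.
The proof of Lemma \ref{lem:variation} then gives least dominating measures $|\gamma|_I$ for
$|I|=1,2$.

\begin{proof}[Proof of Corollary \ref{cor:codim2}]
If $\Gamma=(\gamma,T)$ is a lifting, then $P\le c$ on two-dimensional cells, by the continuity
of $P$. Hence $\gamma$ is a path lifting with $|\gamma|_I\le|\Gamma|_I$.

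Conversely, given a path lifting, repeat the proof of Theorem \ref{thm:upper}, with zero cost on
cells of dimension at least three and with only the term $I=\emptyset$ in $Z_h$. In place of
Lemma \ref{lem:filling}, define $f_h$ to be $u$ on the vertices, an almost shortest representative
on each edge, an almost minimal disc on each two-dimensional face, and any Lipschitz extension on
the remaining cells. Such cells do not exist if $n\le2$, and $f_h$ has zero volume on them if
$N\le2$. We obtain $v_h\to u$ in $L^1(A)$ with
\[
\limsup_{h\to0}\T(v_h,A)\le\mathcal L^n(\Om)+\sum_{|I|=1,2}|\gamma|_I(\Om).
\]
The conclusion follows from Lemma \ref{lem:red} and Theorem \ref{thm:main}.
\end{proof}

We finish by solving the minimum problem for the map studied in \cite{BES}.

\begin{prop}[\textbf{The vortex map}]
Let $n=N=2$, let $\Om$ be the disc of radius $l$ centred at the origin, and let $u(x)=x/|x|$. Then
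\[
\rT(u,\Om)=\int_\Om\big(1+|\partial_1u|+|\partial_2u|\big)\,dx+\pi\min\{1,2l\}.
\]
\end{prop}

\begin{proof}
Let $K$ be the closed unit disc. A first path lifting is $\gamma_R:=u[R]$. For it
$|\gamma|_{\{i\}}\le|\partial_iu|\,dx$. Moreover $P(R)=\pi$ if $R$ contains the origin in its
interior, and $P(R)=0$ if $0\notin R$, so $|\gamma|_{\{1,2\}}\le\pi\delta_0$.

For a second one, write $u=e^{{\rm i}\vartheta}$ with $0\le\vartheta<2\pi$. Let $\gamma_{[a,b]}$ be
the image under $t\mapsto e^{{\rm i}t}$ of the segment from $\vartheta(a)$ to $\vartheta(b)$. Then
$P=0$ and $|\gamma|_{\{i\}}\le|D_i\vartheta|$, and the jump of $\vartheta$ along the horizontal
radius contributes $2\pi l$. Corollary \ref{cor:codim2} now gives the inequality $\le$.

Let $\Gamma=(\gamma,T)$ be any lifting. By the structure theorem for Cartesian currents \cite{GMS},
$T=G_u+S$, where the two currents are mutually singular and $S^\emptyset=0$. Moreover
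$\partial S=-\partial G_u=\delta_0\times\partial\cur K$. Put $\beta:=\frac12(y_1dy_2-y_2dy_1)$, and
let $\phi\in C^\infty_c(\Om,[0,1])$ satisfy $|\nabla\phi|\le2$. Since $|\beta|\le1/2$ on $K$,
\[
\pi\phi(0)=S(d\phi\wedge\beta+\phi\,dy_1\wedge dy_2)\le\sum_I\|S^I\|(\Om\times\R^2).
\]
The supremum of $\phi(0)$ is $\min\{1,2l\}$. Remark \ref{rem:components} and Theorem \ref{thm:main}
give the inequality $\ge$.
\end{proof}

Thus, among the two liftings above, the cheaper one fills the singularity with a disc when $l>1/2$,
and inserts a copy of the unit circle along a radius when $l<1/2$. For the Euclidean area and small
$l$, it is shown in \cite{BES} that it pays to let the inserted loop vary along the radius. The loops
then sweep out the catenoid-like surface found there.

\end{document}
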